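\documentclass{llncs}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{observation}{Observation}
\newcommand{\A}{\mathtt{A}}
\newcommand{\B}{\mathtt{B}}
\let\doendproof\endproof
\renewcommand\endproof{~\hfill\qed\doendproof}

\title{Three Rows and Three Pages:\\ Where Map Folding Becomes Hard}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle
\pagestyle{plain}

\begin{abstract}
We determine exactly where two ordering problems raised by Edmonds in 1997 become intractable. Namely, we prove that {\sc Map Folding}, which asks whether a rectangular grid with prescribed mountain and valley creases can be folded flat, is NP-complete for $3\times n$ maps. Since $2\times n$ maps can be tested in polynomial time, this classifies the problem for every fixed number of rows.

We also prove that {\sc Upward Matching-Partitioned Book Embedding} is NP-complete on three pages, even for graphs of bounded pathwidth. This was the only number of pages left unresolved.
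\end{abstract}

\section{Introduction and Overview}\label{se:intro}

Folding a map is one of the oldest subjects in the combinatorics of paper folding; Lunnon~\cite{lunnon} enumerated the foldings of small maps as early as 1971. Its appeal is that the geometry is trivial. All the squares end up on top of each other, and the only thing to be found is the order of the layers.

Formally, an $m\times n$ \emph{map} is a rectangular sheet divided into $m$ rows and $n$ columns of unit squares, called \emph{cells}. Each unit segment shared by two cells is a \emph{crease} and is labeled as a \emph{mountain} or as a \emph{valley}. The {\sc Map Folding} problem, posed by Edmonds in 1997 (see~\cite{adhl,arkin,gfa}), asks whether the sheet has a flat folded state in which every crease is folded as prescribed.

Flat foldability is NP-hard for general crease patterns~\cite{bern-hayes}, and also for patterns drawn on a square grid with its diagonals~\cite{box}. For maps, the existence of a sequence of \emph{simple} folds can be tested in linear time~\cite{arkin}, and so can the validity of a given order of the layers~\cite{nishat,nw}. Every $1\times n$ map can be folded, and Morgan~\cite{morgan} gave an $O(n^9)$-time algorithm for $2\times n$ maps. The literature leaves the problem open from three rows on; see~\cite{epp-param,epp-survey} for its role in the parameterized complexity of folding.

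Edmonds observed that {\sc Map Folding} is a special case of {\sc Upward Matching-Partitioned Book Embedding} ({\sc UMPBE}). Here the input is a directed acyclic graph whose edges are partitioned into matchings, called \emph{pages}, and the goal is a topological order in which no two edges of the same page cross. Maps give instances with four pages. Akitaya, Demaine, Hesterberg, and Liu~\cite{adhl} showed that {\sc UMPBE} is linear-time solvable on two pages and NP-complete on four, and left three pages open. The other case left open in~\cite{adhl}, that of two pages which need not be matchings, was recently proved NP-complete by Da Lozzo, Frati, and Rutter~\cite{dfr}.

Our main result (Theorem~\ref{th:map}) is that {\sc Map Folding} is NP-complete already on three rows, so that Morgan's algorithm cannot be extended by a single row unless P=NP. We then show that {\sc UMPBE} is NP-complete on three pages (Theorem~\ref{th:book}). For both problems, the threshold lies between two and three.

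Our approach comes from the work of Angelini \emph{et al.}~\cite{beyond} on level planarity. They view a drawing as a collection of layers, each of which ties together the vertex orders on two levels. The resulting problems are tractable if every order is shared by two layers, and NP-complete if it can be shared by three. Their hardness proof uses two non-crossing matchings to pass one order from copy to copy, and a third graph to test one constraint on each copy. The reductions in~\cite{adhl} have a similar structure.

We apply this copy-and-test scheme twice. The difficulty is that there are no levels to keep the copies in place, and that in a map we cannot even choose the graph. For maps, the order that we copy is the one in which two kinds of pleats interleave along a strip of paper. We wind two rows into a spiral, which forces every strip to run through the later ones (Lemmata~\ref{le:spiral}--\ref{le:copy}). The third row turns each strip into a test (Lemma~\ref{le:test}). For book embeddings, we build the levels as the chambers of a corridor and give each copying path just enough edges to traverse it (Lemma~\ref{le:ordering}).

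\section{Preliminaries}\label{se:preliminaries}

\noindent{\bf Layouts.}
Consider a graph whose edges are partitioned into pages, each of which is a matching, and a linear order $<$ of its vertices. If $x<y$, then $x$ is \emph{below}~$y$. An edge \emph{encloses} the vertices that lie strictly between its ends. Two edges \emph{cross} if their four ends alternate. The order is a \emph{layout} if no two edges of the same page cross. A layout of a directed graph is \emph{upward} if every edge has its tail below its head. We use the next observation throughout, often without mention.

\begin{observation}\label{ob:enclose}
A linear order is a layout if and only if every edge encloses both ends or neither end of every other edge of its page.
\end{observation}

In particular, an edge between two vertices that are consecutive in the order crosses nothing. We need two operations on layouts, which we call \emph{doubling} a path and \emph{merging} two edges.

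\begin{lemma}\label{le:double}
Let $z_1,\dots,z_r$ be a path in a layout. Insert vertices $z'_1,\dots,z'_r$, with $z'_t$ next to $z_t$, alternately just below and just above it (starting with either choice). Add each edge $z'_tz'_{t+1}$ to the page of $z_tz_{t+1}$. The result is a layout, and $z'_t<z'_{t+1}$ if and only if $z_t<z_{t+1}$.
\end{lemma}

\begin{proof}
The ends of $z'_tz'_{t+1}$ are displaced from those of $z_tz_{t+1}$ in opposite directions. Hence these two edges are nested and have the same direction. The ends of any other two edges of a page are ordered like the ends of two distinct old edges of that page.
\end{proof}

\begin{lemma}\label{le:merge}
Let $xx'$ and $yy'$ be distinct edges of the same page of a layout, with $x$ and $y$ consecutive. Replacing them with the edge $x'y'$ yields a layout.
\end{lemma}

\begin{proof}
Any third edge of the page encloses all of $x',x,y,y'$ or none of them.
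\end{proof}

\smallskip\noindent{\bf Foldings of maps.}
We regard a map as a graph whose vertices are the cells and whose edges are the creases. In a flat folded state all the cells are stacked over one unit square, and every crease lies over one of its four sides. These sides are the pages. A crease between columns $t$ and $t+1$ is an \emph{east} crease if $t$ is odd and a \emph{west} crease if $t$ is even. Creases between rows are alternately \emph{north} and \emph{south} creases.

The cells face up and down in a checkerboard pattern. A valley puts its face-up cell below its face-down cell, and a mountain does the opposite. Thus, labeling the creases is the same as directing them, and we specify a map by stating which cell of each crease is the lower one. The following characterization is standard; see also~\cite{epp-param} for arbitrary crease patterns.

\begin{theorem}[Edmonds, see~\cite{adhl}; Nishat and Whitesides~\cite{nishat,nw}]\label{th:model}
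A linear order of the cells of a map is the order of the layers in a flat folded state if and only if it is an upward layout on the pages east, west, north, and south.
\end{theorem}

We call such an order a \emph{folding}.

\smallskip\noindent{\bf Word Thinning.}
We reduce from the following problem, which is akin to the problem of finding a longest common subsequence of many words~\cite{maier}.

An instance of {\sc Word Thinning} consists of words $w_0,\dots,w_k$ over $\{\A,\B\}$, with $k\ge1$, each of which starts and ends with $\A$. Let $\alpha$ be the number of $\A$'s in $w_0$. We require every maximal run of $\A$'s in $w_1,\dots,w_k$ to have length $\alpha$. A \emph{solution} is a sequence of words $v_0=w_0,v_1,\dots,v_k$ such that, for $j=1,\dots,k$:
\begin{enumerate}
\item[(i)] $v_j$ is obtained from $v_{j-1}$ by deleting zero or more $\B$'s, and
\item[(ii)] $v_j$ is obtained from $w_j$ by deleting zero or more $\A$'s.
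\end{enumerate}
The \emph{position} of an $\A$ in a word is the number of $\B$'s that precede it. For $j\geq1$, the word $w_j$ is determined by its number $L_j$ of $\B$'s and by the set $P_j\supseteq\{0,L_j\}$ of the positions of its $\A$'s. Under Condition~(i), each $v_j$ has exactly $\alpha$ letters $\A$. Condition~(ii) then says that $v_j$ has $L_j$ letters $\B$ and that all its $\A$'s have positions in~$P_j$.

\begin{lemma}\label{le:words}
{\sc Word Thinning} is NP-hard.
\end{lemma}

\begin{proof}
We reduce from {\sc 3-Coloring}~\cite{gjs}. Let $H$ be a graph with vertices $1,\dots,\nu$. Let $(i_r,i'_r,\gamma_r)$, for $r=1,\dots,\rho$, be all the triples in which $i_ri'_r$ is an edge, $i_r<i'_r$, and $\gamma_r\in\{0,1,2\}$. Set $K=\nu+2$ and $M_r=2K^2+\rho-r$, for $r=0,\dots,\rho$.

The \emph{slots} are the pairs $(i,\gamma)$ with $1\le i\le\nu$ and $\gamma\in\{0,1,2\}$, together with $(0,0)$ and $(\nu+1,0)$. Let $y_r(i,\gamma)=iM_r+\gamma K$. Since $M_r\ge3K$, the values of $y_r$ on distinct slots differ by at least $K$. We set $k=2\rho+1$ and define the words as follows.
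\begin{itemize}
\item $w_0=\A\,(\B^{M_0+2K}\A)^{\nu+1}$. We call its $\A$'s \emph{tokens} and number them $0,\dots,\nu+1$.
\item For $r=0,\dots,\rho$, we have $L_{2r+1}=(\nu+1)M_r$, and $P_{2r+1}$ is the set of the values of $y_r$ on all the slots.
\item For $r=1,\dots,\rho$, we have $L_{2r}=L_{2r-1}-1$. The set $P_{2r}$ consists of $0$, of $L_{2r}$, and of the numbers $y_{r-1}(i,\gamma)$ and $y_{r-1}(i,\gamma)-1$ for all the slots with $1\le i\le\nu$, except for $y_{r-1}(i_r,\gamma_r)$ and $y_{r-1}(i'_r,\gamma_r)-1$.
\end{itemize}
There are $O(\nu^2)$ words, each of length $O(\nu^3)$. We show that $H$ is 3-colorable if and only if there is a solution.

$(\Longrightarrow)$ Let $\chi$ be a proper coloring, and set $\chi(0)=\chi(\nu+1)=0$. Let $v_{2r+1}$ have token $i$ at position $y_r(i,\chi(i))$, for every $i$. Its $\nu+1$ runs of $\B$'s have positive lengths $M_r+(\chi(i+1)-\chi(i))K\le M_r+2K$. Hence $v_1$ is obtained from $w_0$ by deleting $\B$'s, and $v_{2r+1}$ is obtained from $v_{2r-1}$ by shortening each run by one. To get the intermediate word $v_{2r}$, shorten only the first run if $\chi(i_r)=\gamma_r$, and only the last run otherwise. In the former case the positions of tokens $1,\dots,\nu$ all decrease by one, and $\chi(i'_r)\ne\gamma_r$. In the latter case they do not change. In either case the two excluded positions are avoided.

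$(\Longleftarrow)$ Consider a solution and a token $i$ with $1\le i\le\nu$. Its position in $v_0$ is $i(M_0+2K)$, and $v_1$ is obtained by deleting $2K(\nu+1)$ letters. Thus its position in $v_1$ is within $2K\nu$ of $iM_0$. As $M_0>2K(\nu+1)$, this position is $y_0(i,\chi(i))$ for some color $\chi(i)$.

We claim that token $i$ has position $y_r(i,\chi(i))$ in $v_{2r+1}$ for every $r$. For $r\geq 1$, associate each slot $\sigma$ with the interval $[y_{r-1}(\sigma)-\nu-1,\,y_{r-1}(\sigma)]$, which contains $y_r(\sigma)$. These intervals are disjoint. Only $\nu+1$ letters are deleted between $v_{2r-1}$ and $v_{2r+1}$, so the token stays in the interval of its slot. The claim follows by induction.

Suppose that $\chi(i_r)=\chi(i'_r)=\gamma_r$ for some $r$. Since $y_{r-1}(i_r,\gamma_r)\notin P_{2r}$, the single letter deleted from $v_{2r-1}$ precedes token $i_r$, and hence token $i'_r$. Then the latter has position $y_{r-1}(i'_r,\gamma_r)-1\notin P_{2r}$ in $v_{2r}$, a contradiction. So $\chi$ is proper.
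\end{proof}

\section{Map Folding}\label{se:map}

We now turn an instance $w_0,\dots,w_k$ of {\sc Word Thinning} into a map $\mathcal M$ with three rows $b$, $a$, and $c$, in this order. Column $t$ consists of the cells $b_t$, $a_t$, and $c_t$; the crease $b_ta_t$ is north and the crease $a_tc_t$ is south. The columns are numbered from $-1$. It may help to picture rows $a$ and $c$ as the walls of a tunnel through which other parts of the map can run, in the spirit of~\cite{morgan}.

The \emph{strip} of a word $w$ occupies rows $a$ and $c$ of $2|w|+1$ consecutive columns, the first of which is odd. Each letter of $w$ corresponds to a \emph{pleat} on three columns $t,t+1,t+2$, with $t$ odd, and successive pleats share a column. We refer to a pleat by its first column $t$. Its creases are directed according to the following chains.
\begin{align*}
\A\text{-pleat:}\qquad& a_t<a_{t+1}<a_{t+2}<c_{t+2}<c_{t+1}<c_t,\\
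\B\text{-pleat:}\qquad& a_{t+2}<c_{t+2}<c_{t+1}<a_{t+1}<a_t<c_t.
\end{align*}
Successive pleats agree on their common column. Successive cells of a chain share a crease, so the whole chain holds in every folding. Note that row $c$ decreases along any strip.

From left to right, the columns of $\mathcal M$ form blocks $R_0,F_0,R_1,F_1,\dots,R_k,F_k$. Rows $a$ and $c$ are defined as follows.
\begin{itemize}
\item Block $R_0$ consists of columns $-1$ and $0$, with $c_{-1}<a_{-1}<a_0<c_0$.
\item For $j\geq 0$, block $F_j$ is the strip of $w_j$. Its first column $t$ satisfies $a_{t-1}<a_t<c_t<c_{t-1}$.
\item For $j\geq 1$, block $R_j$ has $2\alpha+1$ columns. Each of its columns $t$ satisfies $a_t<a_{t-1}<c_{t-1}<c_t$. Thus $R_j$ is the strip of $\A^\alpha$ read from right to left.
\end{itemize}
Every $F_j$ starts and ends with an odd column. Let $1,\dots,N$ be the columns of~$F_0$. Row $b$ is defined as follows.
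\begin{itemize}
\item We have $b_{-1}<b_0<\dots<b_{N+1}$. For $t>N$, the crease $b_tb_{t+1}$ is directed like $a_ta_{t+1}$.
\item We have $a_t<b_t$ if $t=0$, if $t$ is the middle column of an $\A$-pleat of $F_0$, or if $t>N$ is odd. In all the other columns we have $b_t<a_t$.
\end{itemize}

For the next four lemmata, fix a folding of $\mathcal M$. We use row $b$ only through the chains $a_t<b_t<b_N<a_N<c_N$, which give the following.

\begin{observation}\label{ob:low}
If $t=0$ or $t$ is the middle column of an $\A$-pleat of $F_0$, then $a_t<c_N$.
\end{observation}

Row $c$ splits into maximal monotone paths $U_0,D_0,\dots,U_k,D_k$. The decreasing path $D_j$ starts in the last column of $R_j$ and runs through $F_j$. For $j\geq1$, the increasing path $U_j$ starts in the last column of $F_{j-1}$ and runs through $R_j$, while $U_0=(c_{-1},c_0)$. The first and the last crease of each path are on the same page, its \emph{main page}. This is east for $U_j$ and west for $D_j$.

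Let $Z$ be one of these paths. Its \emph{span} is the set of the cells that lie strictly between its two ends. A cell of the span that is not on $Z$ is enclosed by exactly one crease of $Z$. The cell is \emph{caught} by $Z$ if this crease is on the main page or, equivalently, if an odd number of cells of $Z$ lie below it. We first show that row $c$ spirals inwards.

\begin{lemma}\label{le:spiral}
Each of the paths $U_j$ and $D_j$ catches all the cells that follow it in row~$c$.
\end{lemma}

\begin{proof}
Let $z$ be either the last cell of a path $Z$ or a later cell of row $c$ that is caught by $Z$, and let $z'$ be the cell after $z$ in the row. We claim that
\begin{quote}
$(*)$ if $zz'$ is on the main page of $Z$, or if $z'$ is in the span of $Z$, then $z'$ is caught by $Z$.
\end{quote}
If $zz'$ is on the main page, then $z$ is not the last cell of $Z$, and the crease of $Z$ that encloses $z$ also encloses $z'$. Otherwise, no crease of $Z$ on the page of $zz'$ encloses $z$, so none encloses $z'$. Hence $z'$ is caught if it is in the span. This proves~$(*)$.

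Rename the paths as $Z_1,Z_2,\dots$ from left to right. We prove by induction that the last cell of $Z_{i+1}$ is in the span of $Z_i$. For $i=1$, Observation~\ref{ob:low} gives $c_{-1}<a_0<c_N<c_0$.

Assume the statement for $i$. Say that $Z_i$ increases, the other case being symmetric. Then $Z_{i+1}$ descends from the top cell $x$ of $Z_i$ to a cell $y$, and $Z_{i+2}$ ascends from $y$. All the cells of $Z_{i+1}$ after $x$ are in the span of $Z_i$, so by $(*)$ they are caught by $Z_i$. We walk along $Z_{i+2}$ and show that each cell $z'$ after $y$ is caught by both $Z_i$ and $Z_{i+1}$. Let $z$ be the cell before $z'$.
\begin{itemize}
\item If $zz'$ is on the main page of $Z_{i+1}$, then $z'$ is caught by $Z_{i+1}$. Hence it is in the span of $Z_i$, and by $(*)$ it is caught by $Z_i$.
\item Otherwise $zz'$ is on the main page of $Z_i$, and $z'$ is caught by $Z_i$. Hence $y<z'<x$, and by $(*)$ it is caught by $Z_{i+1}$.
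\end{itemize}
This completes the induction. The spans are therefore nested, so all the cells that follow $Z_i$ lie in its span. By $(*)$, they are all caught by $Z_i$.
\end{proof}

Let $I_q$ be the set of the cells enclosed by the south crease $a_qc_q$. For $p\ne q$, we have $c_p\in I_q$ if and only if $a_p\in I_q$, and in this case $I_p\subseteq I_q$. If $q$ is not the last column, let $\Delta_q$ be the symmetric difference of $I_q$ and $I_{q+1}$.

A cell outside columns $q$ and $q+1$ belongs to $\Delta_q$ if and only if an odd number of $a_q,a_{q+1},c_q,c_{q+1}$ lie below it. This happens if and only if exactly one of the creases $a_qa_{q+1}$ and $c_qc_{q+1}$ encloses it. Hence Observation~\ref{ob:enclose} has the following consequence.

\begin{observation}\label{ob:delta}
If $p\neq q$ and $p\equiv q \pmod 2$, then $\Delta_q$ contains both of $c_p$ and $c_{p+1}$ or neither of them.
\end{observation}

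\begin{lemma}\label{le:parity}
Let $f,\dots,g$ be the columns of $F_j$, and let $q>g$. Then $I_q$ contains an odd number of the cells $c_f,\dots,c_g$. Further, if $q$ is odd and is not the last column, then $c_g\notin\Delta_q$.
\end{lemma}

\begin{proof}
We start with the second statement. If $q$ is an odd column of $R_{j+1}$, then $q+1$ is in $R_{j+1}$ as well, and both $I_q$ and $I_{q+1}$ contain $c_g$. If $q$ is an odd column after $R_{j+1}$, then $c_q$ is caught by $U_{j+1}$. Thus, for some east crease $c_sc_{s+1}$ of $U_{j+1}$,
\[a_{s+1}<a_s<c_g\le c_s<c_q<c_{s+1}.\]
It follows that $a_q\in I_{s+1}\setminus I_s$. So either $a_q$ is enclosed by $a_sa_{s+1}$ and $c_g\in I_q$, or $a_q$ is enclosed by $c_sc_{s+1}$ and $c_g\notin I_q$. Since $c_qc_{q+1}$ and $a_qa_{q+1}$ are east creases, the same alternative holds for column $q+1$. Hence $c_g\notin\Delta_q$.

Next, we show that $c_f\notin\Delta_q$ for even $q>g$. By Lemma~\ref{le:spiral}, the top cell $c_{f-1}$ of $D_j$ is above $c_t$ for every $t\ge f$. It is also above $a_t$, because $a_t<c_t$ or $a_t<c_{t-1}$. Hence $c_{f-1}\notin\Delta_q$, and Observation~\ref{ob:delta} gives $c_f\notin\Delta_q$.

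The east creases pair up $c_f,\dots,c_{g-1}$, and the west creases pair up $c_{f+1},\dots,c_g$. By Observation~\ref{ob:delta}, each $\Delta_q$ with $q>g$ thus contains an even number of the cells $c_f,\dots,c_g$. So it suffices to prove the first statement for $q=g+1$. The cell $a_{g+1}$ is below all of $D_j$. The cell $c_{g+1}$ is caught by $D_j$, so it is above an odd number of cells of $D_j$, and $c_{f-1}$ is not one of them. The statement follows.
\end{proof}

The next lemma plays the role of the ordering gadget of~\cite{beyond}. We say that a $\B$-pleat $p$ \emph{threads} a $\B$-pleat $q$ if $c_p\in I_q$ and $c_{p+1}\in I_{q+1}$. This implies $I_p\subseteq I_q$ and $I_{p+1}\subseteq I_{q+1}$, so threading is transitive.

\begin{lemma}\label{le:copy}
Let $i<j$. Every $\B$-pleat $q$ of $F_j$ is threaded by exactly one $\B$-pleat $\phi_i(q)$ of $F_i$. The map $\phi_i$ is strictly increasing on the $\B$-pleats of $F_j$.
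\end{lemma}

\begin{proof}
Since $c_{q+1}<a_{q+1}<a_q<c_q$, the set $I_{q+1}$ lies below $I_q$, and $\Delta_q$ is their union. By Lemma~\ref{le:parity} and Observation~\ref{ob:delta}, the east creases pair up the cells of row $c$ of $F_i$ that lie in $\Delta_q$, and an odd number of these cells lie in $I_q$. Hence some east crease $c_pc_{p+1}$ of $F_i$ joins $I_q$ and $I_{q+1}$. As $c_{p+1}<c_p$, we have $c_p\in I_q$ and $c_{p+1}\in I_{q+1}$. The pleat $p$ is a $\B$-pleat, since in an $\A$-pleat we would have $c_{p+1}\in I_p\subseteq I_q$.

Any pleat $p$ that threads $q$ satisfies $c_{q+1}<c_{p+1}<a_q<c_p<c_q$. Row $c$ decreases along $F_i$, so only one of its creases in $F_i$ encloses $a_q$, and $p$ is unique. Finally, let $q'>q$ be another $\B$-pleat of $F_j$ and let $p'=\phi_i(q')$. Then $c_{p'}<c_{q'}<c_{q+1}<c_p$, hence $p'>p$.
\end{proof}

The third row now provides the test that is applied to each copy.

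\begin{lemma}\label{le:test}
Let $q$ and $q+2$ be $\B$-pleats of $F_j$, with $j\ge1$. Then no $\A$-pleat of $F_0$ lies between $p=\phi_0(q)$ and $p'=\phi_0(q+2)$.
\end{lemma}

\begin{proof}
The sets $I_q,I_{q+1},I_{q+2},I_{q+3}$ are disjoint, and each lies below the previous one. We show by induction that $c_s\in\Delta_{q+1}=I_{q+1}\cup I_{q+2}$ for $p<s\le p'$. This holds for $s=p+1$. Suppose that it holds for some $s<p'$. If $s$ is even, then $c_{s+1}\in\Delta_{q+1}$ by Observation~\ref{ob:delta}. If $s$ is odd, the same observation gives $c_{s+1}\in\Delta_q\cup\Delta_{q+2}$. Moreover, $c_{s+1}$ lies between $c_{p'}\in I_{q+2}$ and $c_{p+1}\in I_{q+1}$, so it is neither in $I_q$ nor in $I_{q+3}$. This completes the induction.

Consequently, for $p<s\le p'$, the cell $a_s$ is in $I_{q+1}\cup I_{q+2}$ too. Since $c_{p'+1}\in I_{q+3}$, we get $a_s>c_{p'+1}>c_N$. By Observation~\ref{ob:low}, column $s$ is not the middle column of an $\A$-pleat.
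\end{proof}

The next two lemmata establish the correctness of the reduction.

\begin{lemma}\label{le:sound}
If $\mathcal M$ has a folding, then $w_0,\dots,w_k$ has a solution.
\end{lemma}

\begin{proof}
For $j\ge1$, let $X_j$ be the set of the $\B$-pleats of $F_0$ that thread a $\B$-pleat of $F_j$. Obtain $v_j$ from $w_0$ by deleting the $\B$'s whose pleats are not in $X_j$. For $j\ge2$ and a $\B$-pleat $q$ of $F_j$, Lemma~\ref{le:copy} and transitivity give $\phi_0(q)=\phi_0(\phi_{j-1}(q))$. Thus $X_j\subseteq X_{j-1}$, and Condition~(i) holds.

By Lemma~\ref{le:copy}, the word $v_j$ has $L_j$ letters $\B$, and $\phi_0$ maps the $x$-th $\B$ of $w_j$ to the $x$-th $\B$ of $v_j$. Let $x\in\{0,\dots,L_j\}\setminus P_j$. Then $0<x<L_j$, and the $x$-th and the $(x+1)$-th $\B$ are adjacent in $w_j$. By Lemma~\ref{le:test}, no $\A$ of $v_j$ has position $x$. Hence Condition~(ii) holds.
\end{proof}

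For the converse we insert and remove pleats, which is a two-row version of the crimps of Arkin \emph{et al.}~\cite{arkin}.

\begin{lemma}\label{le:complete}
If $w_0,\dots,w_k$ has a solution, then $\mathcal M$ has a folding.
\end{lemma}

\begin{proof}
Let $v_0,\dots,v_k$ be a solution, and set $v_j=\A^\alpha$ for $k<j\le2k$. Each $v_j$ with $1\le j\le 2k$ is obtained from $v_{j-1}$ by deleting $\B$'s. We first lay out disjoint strips $S_0,\dots,S_{2k}$ of these words and then join them. Cells are always listed from bottom to top. A $\B$-pleat $t$ is \emph{tight} if $a_{t+1},a_t$ are consecutive and $c_{t+2},c_{t+1}$ are consecutive.

\smallskip\noindent\emph{Step 1: the three rows of $F_0$.}
Start from $b_1,a_1,c_1$. For $t=1,3,\dots,N-2$, replace the consecutive cells $b_t,a_t,c_t$ with
\begin{align*}
&b_t,\ a_t,\ a_{t+1},\ b_{t+1},\ b_{t+2},\ a_{t+2},\ c_{t+2},\ c_{t+1},\ c_t&&\text{if $t$ is an $\A$-pleat,}\\
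&b_t,\ b_{t+1},\ b_{t+2},\ a_{t+2},\ c_{t+2},\ c_{t+1},\ a_{t+1},\ a_t,\ c_t&&\text{if $t$ is a $\B$-pleat.}
\end{align*}
In both lists, the creases among the nine cells have the prescribed directions, and no two of them on the same page cross. The only creases that leave the list are the west creases at $b_t,a_t,c_t$, and no new west crease encloses these three cells. We thus obtain a folding of columns $1,\dots,N$. Its rows $a$ and $c$ form the strip $S_0$, whose $\B$-pleats are all tight. The cells $b_N,a_N,c_N$ are consecutive and $c_1$ is the highest cell. Since $w_0$ starts with $\A$, the two lowest cells are $b_1,a_1$.

\smallskip\noindent\emph{Step 2: the other strips.}
For $j=1,\dots,2k$, assume that the $\B$-pleats of $S_{j-1}$ are tight. By Lemma~\ref{le:double}, double row $a$ of $S_{j-1}$ starting below it, and double row $c$ starting above it. Join the two new cells of each column by a south crease. Its ends are displaced in opposite directions from those of the south crease that it copies, so, as in Lemma~\ref{le:double}, no crossing arises. The new cells form a strip of $v_{j-1}$. Its $\B$-pleats are tight, because in a tight $\B$-pleat $t$ the copies of $a_{t+1}$ and $a_t$ are both inserted between these two cells, and the same holds for $c_{t+2}$ and $c_{t+1}$.

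We obtain $S_j$ by removing from the new strip, one at a time, the $\B$-pleats that are deleted in $v_j$. Let $t$ be such a pleat. It is neither the first nor the last one, since $v_{j-1}$ starts and ends with $\A$. Using Lemma~\ref{le:merge}, we merge
\begin{itemize}
\item the west creases $a_{t-1}a_t$ and $a_{t+1}a_{t+2}$ into $a_{t-1}a_{t+2}$,
\item the east creases $c_tc_{t+1}$ and $c_{t+2}c_{t+3}$ into $c_tc_{t+3}$, and
\item the south creases $c_ta_t$, $a_{t+1}c_{t+1}$, and $c_{t+2}a_{t+2}$ into $c_ta_{t+2}$, in two steps.
\end{itemize}
Then we discard $a_t,a_{t+1},c_{t+1},c_{t+2}$ and regard $a_{t+2}$ and $c_t$ as a single column. The new creases have the right directions. Namely, we have $a_{t+2}<c_t$ and $c_{t+3}<c_t$. Further, $a_{t+1}a_{t+2}$ did not enclose $a_t$, so it did not enclose $a_{t-1}$; hence $a_{t-1}<a_{t+2}$ if and only if $a_{t-1}<a_t$. The other $\B$-pleats of the new strip remain tight.

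Let $a^j,c^j$ be the cells of the first column of $S_j$, and let $\bar a^j,\bar c^j$ be those of its last column. These columns are odd and are not affected by the removals. So each of the lists
\[
b_1,a^{2k},\dots,a^0;\qquad
b_N,\bar a^{2k},\dots,\bar a^0,\bar c^0,\dots,\bar c^{2k};\qquad
c^0,\dots,c^{2k}
\]
consists of consecutive cells. The first list is at the bottom of the order and the third is at the top. So far, the cells of the second list have no east creases, and those of the other two lists have no west creases.

\smallskip\noindent\emph{Step 3: joining the strips.}
For $j=1,\dots,k$, let $j'=2k+1-j$. We use $S_{j'}$, read from right to left, as $R_j$, and we put $S_j$ in the place of $F_j$. To this end we add the east creases $\bar a^{j-1}\bar a^{j'}$ and $\bar c^{j-1}\bar c^{j'}$, and the west creases $a^{j'}a^j$ and $c^{j'}c^j$. They have the prescribed directions. Each of these four families is nested and lies within one of the three lists, so there are no crossings.

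Next, we place $c_{-1},b_{-1},a_{-1},a_0,b_0$ below all the cells and $c_0$ above all of them. The east creases $a_{-1}a_0$, $b_{-1}b_0$, and $c_{-1}c_0$ are nested; the first two enclose no old cell and the third encloses all of them. The south crease $c_{-1}a_{-1}$ encloses only $b_{-1}$, and $a_0c_0$ encloses all the old cells. The two new north creases and the west crease $b_0b_1$ join consecutive cells. Finally, the west crease $a_0a^0$ encloses $b_0,b_1,a^{2k},\dots,a^1$, and the west crease $c^0c_0$ encloses $c^1,\dots,c^{2k}$. Each of these two sets is matched within itself by west creases. Hence we still have an upward layout.

\smallskip\noindent\emph{Step 4: the missing $\A$-pleats.}
For $j=1,\dots,k$, the word $w_j$ is obtained from $v_j$ by inserting $\A$'s. To insert an $\A$-pleat at an odd column of $S_j$, replace its cell in row $a$ with an increasing path of three consecutive cells, and its cell in row $c$ with a decreasing path of three consecutive cells. The new east and west creases join consecutive cells, and three nested south creases take the place of the old one. After all the insertions, rows $a$ and $c$ are those of $\mathcal M$.

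\smallskip\noindent\emph{Step 5: the rest of row $b$.}
Double the path $a_{N+1},a_{N+2},\dots$, starting below it, and call the new cells $b_{N+1},b_{N+2},\dots$. Each new north crease joins consecutive cells. So does the east crease $b_Nb_{N+1}$, since $a_{N+1}=\bar a^{2k}$ was just above $b_N$. All the directions are as prescribed, hence we have a folding of $\mathcal M$.
\end{proof}

Putting everything together yields the dichotomy for maps.

\begin{theorem}\label{th:map}
{\sc Map Folding} is NP-complete for $3\times n$ maps. More generally, for fixed $m$, the problem for $m\times n$ maps is polynomial-time solvable if $m\le2$ and NP-complete if $m\ge3$.
\end{theorem}

\begin{proof}
The case $m\le2$ is due to Morgan~\cite{morgan}. Membership in NP follows from Theorem~\ref{th:model}. The map $\mathcal M$ can be built in polynomial time, so Lemmata~\ref{le:words},~\ref{le:sound}, and~\ref{le:complete} prove NP-hardness for $m=3$.

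To pass from $m$ rows to $m+1$, append a row $e$ after the last row $d$. Direct $e_te_{t+1}$ like $d_td_{t+1}$, and let $e_t<d_t$ if and only if $t$ is odd. A folding of the old map extends to the new one by Lemma~\ref{le:double}, as the creases $d_te_t$ join consecutive cells. Conversely, a folding of the new map restricts to a folding of the old one.
\end{proof}

The proof also shows how little can be added to the problem on two rows. Lemma~\ref{le:sound} depends on row $b$ only through Observation~\ref{ob:low}. Hence it is NP-complete to decide whether a $2\times n$ map has a folding in which one given cell lies above all the cells of a given set.

\section{Upward Matching-Partitioned Book Embedding}\label{se:book}

This section reduces {\sc UMPBE} on any number of pages to {\sc UMPBE} on three pages, called red, blue, and green. As in~\cite{beyond}, red and blue copy an order and green tests the copies.

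It is convenient to sweep an order from bottom to top while keeping one stack per page. An edge is pushed at its tail and popped at its head. A topological order is a layout if and only if every edge is on top of its stack when its head is reached.

The \emph{sorting gadget} consists of $n$ disjoint directed paths. Each has $2n+2$ edges, whose colors are $(\text{green},\text{red})^n$, green, blue. It carries out the familiar procedure for sorting with three stacks (see~\cite{tarjan} for networks of stacks), with a sequence of colors that does not depend on the permutation.

\begin{lemma}\label{le:sort}
Suppose that, during a sweep, the first edges of the $n$ paths are the top $n$ elements of the green stack, in any order. Then the internal vertices of the paths can be placed next so that the last edges become the top $n$ elements of the blue stack, in any prescribed order, and no edge outside the gadget is touched.
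\end{lemma}

\begin{proof}
View each path as an item, which each of its internal vertices moves from one stack to another. An item has to make $n$ round trips from green to red, and then move to blue. We select the items in the order in which they have to enter the blue stack. In each round, we first move the items above the selected one from green to red. The selected item then makes all its remaining round trips and moves to blue. Finally, the other items return to green. An item makes at most $n-1$ round trips before it is selected, so all these moves are available.
\end{proof}

Let $G$ be an instance of {\sc UMPBE} with vertices $1,\dots,n$ and pages $E_1,\dots,E_h$, and set $\ell=2h+2$. The \emph{ordering gadget} has \emph{guards} $l_j$ and $u_j$ for $0\le j\le\ell$, and vertices $x_{i,j}$ for $1\le i\le n$ and $1\le j\le\ell$. Its edges are as follows.
\begin{itemize}
\item For $0\le j<\ell$, it has the edges $(l_j,u_{j+1})$ and $(u_j,l_{j+1})$ and, if $j\ge1$, the edges $(x_{i,j},x_{i,j+1})$ for all $i$. They are red if $j$ is odd and blue if $j$ is even.
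\item For $j\notin\{1,\ell\}$, it has the green edge $(l_j,u_j)$.
\item For each $j\in\{1,\ell\}$, it has an \emph{anchor} with its own new vertices. The anchor contains a directed path $l_j,p_0,p_1,\dots,p_n$, whose first edge is green and whose other edges are alternately red and blue. It contains a directed path $p'_1,\dots,p'_n,u_j$, whose edges are alternately red and green, the last one being green. Finally, it contains two sorting gadgets. The $i$-th path of the first leads from $p_i$ to $x_{i,j}$, and that of the second leads from $x_{i,j}$ to $p'_i$.
\end{itemize}
The edges $(x_{i,1},x_{i,2})$ and $(x_{i,\ell-1},x_{i,\ell})$ are red, so every color is a matching. The vertices $x_{i,j}$ with $1<j<\ell$ have no green edge.

\begin{lemma}\label{le:ordering}
In every upward layout of the ordering gadget, the vertices $x_{1,j},\dots,x_{n,j}$ appear in the same relative order for all even $j$.
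\end{lemma}

\begin{proof}
The directions of the edges force $l_0<u_0<l_1<u_1<\dots<l_\ell<u_\ell$. Let $J_j$ be the set of the vertices strictly between $l_j$ and $u_j$. The anchors force $x_{i,1}\in J_1$ and $x_{i,\ell}\in J_\ell$.

The edges $(l_j,u_{j+1})$ and $(u_j,l_{j+1})$ are nested. By Observation~\ref{ob:enclose}, any other edge of their color has both ends or neither end in $J_j\cup J_{j+1}$. Thus, a red or blue edge whose tail is in $J_j$, with $1\le j<\ell$, has its head in $J_{j-1}\cup J_j\cup J_{j+1}$. As the edge is directed upward, the head is in $J_j\cup J_{j+1}$.

The path $x_{i,1},\dots,x_{i,\ell}$ leads from $J_1$ to $J_\ell$ with only $\ell-1$ edges, so it has to advance at every step. Hence $x_{i,j}\in J_j$ for all $j$. For fixed $j$, the edges $(x_{i,j},x_{i,j+1})$ are then pairwise nested, so the relative order is reversed from $J_j$ to $J_{j+1}$.
\end{proof}

\begin{theorem}\label{th:book}
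{\sc Upward Matching-Partitioned Book Embedding} is NP-complete on three pages, even for graphs of bounded pathwidth.
\end{theorem}

\begin{proof}
A given order can be checked in polynomial time, so the problem is in NP. Let $G'$ be the ordering gadget together with a green edge $(x_{i,2r},x_{i',2r})$ for every $r=1,\dots,h$ and every $(i,i')\in E_r$. The graph $G'$ is acyclic, has polynomial size, and each of its colors is a matching. We show that $G'$ has an upward layout if and only if $G$ has one.

$(\Longrightarrow)$ Order the vertices of $G$ according to the common order given by Lemma~\ref{le:ordering}. For each $r$, the green copy of $E_r$ shows that the edges of $E_r$ are directed upward and do not cross.

$(\Longleftarrow)$ Order the guards as $l_0,u_0,\dots,l_\ell,u_\ell$. Place $x_{1,j},\dots,x_{n,j}$ between $l_j$ and $u_j$, in the order of the given layout of $G$ if $j$ is even and in the reverse order if $j$ is odd. For each $j$, the edges from the vertices with index $j$ to those with index $j+1$ are nested, and two such families of the same color occupy disjoint intervals. The copy of $E_r$ is directed upward, has no crossing, and is enclosed by $(l_{2r},u_{2r})$.

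It remains to place the anchor for $j\in\{1,\ell\}$. Between $l_j$ and $u_j$ we put, in this order: $p_0,\dots,p_n$; the internal vertices of the first sorting gadget; the vertices $x_{i,j}$; the internal vertices of the second sorting gadget; and $p'_1,\dots,p'_n$. The edges of the two paths through the $p_i$ and through the $p'_i$ join consecutive vertices. By Lemma~\ref{le:sort}, each sorting gadget can deliver its blue edges in the order in which they are popped, without disturbing the other edges. Hence we have an upward layout of $G'$.

Finally, by Theorems~\ref{th:model} and~\ref{th:map} we may take $G$ to be a map with three rows, so that $h=4$. Number its cells column by column, so that adjacent cells have numbers that differ by at most three. Let $Y_i$ consist of the guards, of the two vertices $p_0$, and of all the vertices $x_{i',j}$, $p_{i'}$, and $p'_{i'}$ with $i-3\le i'\le i$. For $i=1,\dots,n$, take the bag $Y_i$ repeatedly, adding to it the ends of one edge at a time along the $i$-th paths of the four sorting gadgets. This is a path decomposition of $G'$ of constant width.
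\end{proof}

\section{Conclusions and Open Problems}\label{se:conclusions}

We have shown that {\sc Map Folding} is NP-complete on three rows and that {\sc Upward Matching-Partitioned Book Embedding} is NP-complete on three pages. Together with the algorithms of~\cite{morgan} and~\cite{adhl}, this determines the complexity of the two problems for every fixed number of rows and of pages.

Our reduction turns a graph with $\nu$ vertices into a map with $O(\nu^5)$ columns, so it says little about the best possible exponential running time. Can $3\times n$ maps be tested in $2^{o(n)}$ time? On the tractable side, it would be interesting to lower the $O(n^9)$ bound for two rows.

Another question lies between our two theorems. A map with two rows uses only three pages and can be tested efficiently, whereas instances of bounded pathwidth on three pages are hard. We do not know the complexity of folding a $2\times n$ map in which some of the creases between the two rows have been slit open.

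\end{document}
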